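\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=purple,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\bits}{\{\pm1\}}
\newcommand{\BPL}{\mathsf{BPL}}
\newcommand{\DSPACE}{\mathsf{DSPACE}}
\newcommand{\RandomRead}{\mathsf{RandomRead}}
\DeclareMathOperator{\sign}{sign}

\title{Fooling Non-Oblivious Read-$k$ Branching Programs\\
with Subpolynomial Seed Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every constant $k$, we construct an explicit pseudorandom generator
with seed length $n^{o(1)}$ for (syntactic) read-$k$ branching programs of
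polynomial size. The programs need not be oblivious: the next variable may
depend on the current state, and the generator knows nothing about the
order of the reads. The seed length is $n^{O(1/\log^* n)}$ in general and
$2^{O(\sqrt{\log n\log\log n})}$ for $k=2$. We know of no published
generator with seed length $o(n)$ for this model, even for $k=2$ and size
$n^2$. It follows that read-$k$ $\BPL$ with random access to the random
tape is contained in deterministic space $n^{o(1)}$.
\end{abstract}

\section{Introduction}

A machine with little space cannot store its random bits, so its power
depends on how it is allowed to return to them. When each bit is read once,
polynomial time and logarithmic space give the class $\BPL$.
Nisan~\cite{Nis92} fooled such machines with a seed of $O(\log^2 n)$ bits,
Saks and Zhou~\cite{SZ99} simulated them in space $O(\log^{3/2}n)$, and a
recent preprint of OpenAI~\cite{Ope26} states that $\BPL=\mathsf L$. When
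bits may be reread freely~\cite{Nis93}, derandomization in small space is
known only under hardness assumptions~\cite{KvM02}.

Between these extremes lie machines that read each bit at most $k$ times.
Impagliazzo, Nisan and Wigderson~\cite{INW94} fooled such machines when the
random-tape head moves between adjacent cells. For constant $k$, Cheng and
Wu~\cite{CW26} placed this local model in $\mathsf{SC}^2$, and Cheng, Huang
and Wu~\cite{CHW26} proved that it has exactly the power of $\BPL$. These
results use the fact that a local head crosses each cut of the tape only
$O(k)$ times. That fact is lost once the head may jump. There are
read-twice sequences for which every arrangement of the bits on a tape
makes a local head visit some cell $\Omega(n)$ times~\cite{GV20}. The
general model, which~\cite{CHW26} mention last in their survey of related
models, is the following.

\begin{definition}[Read-$k$ Branching Program]
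A \emph{branching program} on $z_1,\dots,z_n\in\bits$ is a directed acyclic
graph with a start node. Each sink is accepting or rejecting. Every other
node is labeled by a variable and has one outgoing edge for each value of
that variable. The \emph{size} is the number of nodes. The program is
\emph{read-$k$} if no variable labels more than $k$ nodes of any directed
path.
\end{definition}

This is the standard, or \emph{syntactic}, definition. Exponential lower
bounds for it were proved in the early 1990s by
Okol'nishnikova~\cite{Oko93} and by Borodin, Razborov and
Smolensky~\cite{BRS93}. Pseudorandom generators have lagged far behind.
For $k=1$, Forbes and Kelley~\cite{FK18} obtained polylogarithmic seed
length when the reading order is unknown but \emph{oblivious}, that is, the
same on all inputs. Chen, Lyu, Tal and Wu~\cite{CLTW23} extended this to
adaptive orders. For $k\ge2$, the generator of Impagliazzo, Meka and
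Zuckerman~\cite{IMZ19} applies, but its seed length $s^{1/2+o(1)}$ for size
$s$ is trivial once $s\ge n^2$. The other published generators that we know
for Boolean inputs require obliviousness. Bogdanov, Papakonstantinou and
Wan~\cite{BPW12} obtained seed length $(1-\Omega(1))n$. Gurjar and
Volk~\cite{GV20} obtained $\widetilde O(n^{1-1/2^{k-1}})$ when the reading
sequence is given to the generator, and Doron and Lang~\cite{DL26} improved
their bound in the same setting.

The corresponding uniform model is as follows.

\begin{definition}[$\RandomRead_k$-$\BPL$]
A \emph{random-access read-$k$ machine} obtains a random bit by writing its
address on the work tape and making a query. On every input, and for every
sequence of answers to its queries, whether or not the answers are
consistent, it must obey its time and space bounds and query each address
at most $k$ times. The class $\RandomRead_k$-$\BPL$ consists of the
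languages decided by such machines in polynomial time and logarithmic
space, with error at most $1/3$ over a uniformly random tape.
\end{definition}

The question we address is whether a bound on the number of reads is by
itself enough for derandomization, with no locality and no fixed order.

\subsection{Our Results}

A map $\mathcal G:\{0,1\}^{\ell}\to\bits^n$ is an
\emph{$\varepsilon$-generator} for a class of programs if each of them
accepts the output of $\mathcal G$ on a uniform seed with probability
within $\varepsilon$ of its acceptance probability on a uniform input. It
is \emph{explicit} if each output bit is computable from the seed in space
$O(\ell)$ and time $\mathrm{poly}(n,\ell)$. Throughout, $n\ge4$,
$0<\varepsilon\le1/2$, and logarithms are in base two unless indicated.

\begin{theorem}[General Read-$k$ Programs]\label{thm:main}
Let $k,d\ge1$ be integers and let $0<\delta\le1$. Put $K_1=k$ and
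$K_{l+1}=K_l2^{K_l}$. There is an explicit $\varepsilon$-generator for
read-$k$ branching programs of size $s$ on $n$ variables with seed length
\[
 O\!\left((96/\delta)^{2K_d}\cdot n^{\frac1{d+1}+\delta}\cdot
 \log(n/\varepsilon)\log(ns/\varepsilon)\right).
\]
In particular, for every constant $k$, the seed length can be made
\[
 n^{O(1/\log^* n)}\cdot\log(n/\varepsilon)\log(ns/\varepsilon).
\]
\end{theorem}

For constant $k$ and $\varepsilon$, the seed length is thus $n^{o(1)}$ for
all programs of size $2^{n^{o(1)}}$. With $d=1$ the theorem is nontrivial
for $k$ up to $c\log n$, for a constant $c>0$. Up to the value of $c$, this
is the range of the lower bounds of~\cite{BRS93}. For two reads we prove a
much stronger bound.

\begin{theorem}[Read-Twice Programs]\label{thm:two}
There is an explicit $\varepsilon$-generator for read-twice branching
programs of size $s$ on $n$ variables with seed length
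\[
 2^{O(\sqrt{\log n\log\log n})}\cdot\log(n/\varepsilon)\log(ns/\varepsilon).
\]
\end{theorem}

Enumerating the seeds gives deterministic simulations.

\begin{corollary}\label{cor:machines}
For every constant $k$,
\[
 \RandomRead_k\text{-}\BPL\subseteq\DSPACE\bigl(n^{O(1/\log^* n)}\bigr).
\]
Moreover,
$\RandomRead_2\text{-}\BPL\subseteq
\DSPACE\bigl(2^{O(\sqrt{\log n\log\log n})}\bigr)$.
\end{corollary}

The proofs are self-contained and do not use~\cite{Ope26}. They do not
reach polylogarithmic seed length, and for $k\ge3$ the exponent tends to
zero very slowly.

\subsection{Other Related Read-$k$ Models}

A program is \emph{semantically} read-$k$ if the bound on reads is required
only on paths followed by actual inputs. For $k\ge2$ this model is
stronger~\cite{BJS01}, and our theorems do not cover it. We use the
syntactic condition to ensure that the two end nodes of a piece of
computation determine a small set of variables that it can read. The
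visit bound in~\cite{CHW26} is semantic, so their machines and ours are
restricted in different ways, and their theorem is not a special case of
ours. For general programs of linear length, lower bounds are
known~\cite{Ajt05}, and the generator of~\cite{BPW12} has linear stretch
over sufficiently large alphabets.

\section{Technical Overview}

\paragraph{From noise to a generator.}
Let $F$ be the multilinear polynomial computed by a read-$k$ program. For
$x\in\bits^n$ and $0<\rho<1$, the value $F(\rho x)$ is the acceptance
probability on a noisy copy of $x$. We show that $\E F(\rho x)$ is close to
$F(0)$ whenever $x$ is $q$-wise independent, for $q=n^{o(1)}$ and
$\rho=n^{-o(1)}$. This follows the paradigm of bounded independence plus
noise of Haramaty, Lee and Viola~\cite{HLV18}. The polarizing random walk
of Chattopadhyay, Hatami, Hosseini and Lovett~\cite{CHHL19} then gives a
generator with seed length about $q/\rho^2$.

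\paragraph{Trading one read for two copies.}
We start from the expansion of Forbes and Kelley~\cite{FK18}. It writes
$F(\rho x)$ as a low-degree polynomial plus remainders of the form
\[
 \E_{u,z}\bigl[H(x,u)\,A(u,z)\,B(z)\bigr].
\]
The variables are split into sets $L$ and $R$. Here $u$ is uniform on $L$,
$z$ is a noisy copy of $x$ on $R$, and $H$ has degree $t$ and carries a
factor $\rho^t$. The function $B$ is a final part of the computation that
reads only $R$, and $A$ is the part before it. In a read-once program $A$
does not read $R$, and Parseval's identity bounds the remainder. In a
read-$k$ program $A$ does read $z$, which is correlated with $x$.

We apply Cauchy--Schwarz over $z$, as in the multiparty lower bounds of
Babai, Nisan and Szegedy~\cite{BNS92}. This removes $B$ and leaves two
copies $A(u,z)A(u',z)$. The resulting second moment is at most $\rho^{2t}$
for uniform $x$. It stays small for $q$-wise independent $x$ provided that
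the product of the two copies is itself fooled.

\paragraph{The obstacle created by adaptivity.}
Each copy reads every variable of $R$ at most $k-1$ times. However, the
copies see different assignments $u$ and $u'$, so they may read $R$ in
unrelated orders and cannot be run side by side. Their product is only a
read-$2(k-1)$ program, and induction on $k$ fails.

\paragraph{Synchronizing the copies.}
Following~\cite{Oko93,BRS93}, we cut the computation into blocks and sum
over the nodes at the cuts. We do this \emph{before} making copies. Then
the copies of a block read the same small set of variables, although not in
the same order, and we may regard them as one block. We measure progress by
the number of blocks that read a variable. One round of the argument above
lowers this number by one for all variables, except for those in the single
block where the split into $L$ and $R$ falls. We call these variables
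\emph{exceptional} and carry them along. After $k$ rounds only exceptional
variables remain.

\paragraph{Recursion on the exceptional variables.}
With $O(k^2Q)$ blocks, at most $n/Q$ variables become exceptional, and each
is now read up to $k2^k$ times. We cut the resulting program into blocks
afresh and repeat. The cost of summing over the nodes at the cuts is
\emph{added} to the logarithm of the inverse error, so the factors $Q$ from
different levels do not multiply. After $d$ levels with $Q=n^{1/(d+1)}$,
only $Q$ variables remain, and $Q$-wise independence fools any function of
them. The number of reads grows exponentially at each level, which limits
$d$ to about $\log^* n$.

\paragraph{Two reads.}
For $k=2$ we have $2(k-1)=k$, and the number of reads need not grow. To
exploit this we split at a single read rather than at a block, using an
expansion that depends on the current node as in~\cite{CLTW23}. The two
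copies then factor into read-twice programs on disjoint small sets, and the
recursion can run for many more levels.

\section{The Generator and Its Analysis}

\paragraph{Some basic definitions.}
For a vector $y$ and a set $S$ of coordinates, put $y_S=\prod_{i\in S}y_i$.
Let $V\subseteq[n]$. For $y\in[-1,1]^V$, we write $z\sim y$ if
$z\in\bits^V$ has independent coordinates with $\E z_i=y_i$. Its density
with respect to the uniform distribution is $\prod_{i\in V}(1+y_iz_i)$. A
function $f:\bits^V\to\mathbb R$ is extended to $[-1,1]^V$ by
\[
 f(y)=\E_{z\sim y}f(z)=\sum_{S\subseteq V}\widehat f(S)\,y_S .
\]
If $y$ has further coordinates, they are ignored. Products of functions are
always formed on $\bits^V$ first and extended afterwards. A random vector
of signs is \emph{$q$-wise independent}, for real $q\ge0$, if every set of
at most $q$ of its coordinates is uniformly distributed.

Fix $0<\delta\le1$ and $0<\rho\le n^{-\delta}$. We say that $f$ is
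\emph{$(q,\lambda)$-fooled} if
\[
 \bigl|\E f(\rho x)-f(0)\bigr|\le n^{-\lambda}
\]
for every $q$-wise independent $x\in\bits^V$.

\paragraph{Organization of this section.}
Section~\ref{sec:products} defines a class of functions that is closed
under the operations we need. Section~\ref{sec:copies} bounds a single
remainder. Section~\ref{sec:recursion} carries out the recursion for
general $k$, and Section~\ref{sec:twice} treats $k=2$.
Section~\ref{sec:generator} builds the generator and proves the results
stated in the introduction.

\subsection{Products of Segments}\label{sec:products}

Call a program \emph{balanced} if every node $v$ is reachable from the
start node and, for each $i$, all paths from the start node to $v$ contain
the same number $c(v,i)$ of nodes labeled $z_i$ before $v$.

\begin{lemma}\label{lem:balanced}
Every read-$k$ program of size $s$ is equivalent to a balanced read-$k$
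program of size at most $3kns$ with at most one accepting sink.
\end{lemma}

\begin{proof}
Delete the unreachable nodes and merge the accepting sinks. Let
$c(v,i)\le k$ be the maximum number of nodes labeled $z_i$ before $v$ on a
path from the start node. Consider an edge from a node $v$ labeled $z_j$ to
a node $v'$. For each $i$, insert on this edge
$c(v',i)-c(v,i)-\mathbf 1[i=j]\ge0$ dummy nodes labeled $z_i$, each with
both edges leading to the next node. By induction along a topological
order, the new program is balanced with the same values $c(v,i)$ at the old
nodes. Every path extends to one from the start node to a sink, so the
program is read-$k$. Each of the at most $2s$ edges receives at most $kn$
new nodes.
\end{proof}

Until Section~\ref{sec:generator}, fix a balanced program $P$ with at most
$M$ nodes, where $M\ge3n$.

\begin{definition}[Segments and Products]
A \emph{segment} on $V\subseteq[n]$ is a triple $(v,v',\sigma)$, where $P$
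has a path from $v$ to $v'$ and $\sigma\in\bits^{[n]\setminus V}$. Its value
at $z\in\bits^V$ is $1$ if the computation of $P$ on $(z,\sigma)$, started
at $v$, reaches $v'$, and is $0$ otherwise. We say that it \emph{reads}
$i\in V$ exactly $c(v',i)-c(v,i)$ times.

A \emph{product} on $V$ is a finite list of segments on $V$, identified with
the product of their values. The \emph{load} of $i\in V$ is the total number
of times the segments read $i$, and the \emph{length} is the sum of the
loads. A \emph{$K$-product} is a product with all loads at most $K$.
\end{definition}

By balance, every path from $v$ to $v'$ reads $i$ exactly
$c(v',i)-c(v,i)$ times. Hence a product does not depend on variables of
load zero. Fixing some variables gives a product on the remaining ones with
unchanged loads, and multiplying two products adds their loads. Different
segments of a product may have different assignments $\sigma$.

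We number the reads of a product by going through its segments in order,
counting only variables of $V$.

\begin{lemma}[Cutting]\label{lem:cut}
Let $G$ be a product on $V$ of length $\ell$.
\begin{enumerate}
\item For $1\le p\le\ell$, $G$ is a sum of at most $M$ products $AB$ with
the same loads as $G$, where $A$ has length $p-1$ and $B$ starts at the node
that makes read $p$. We call this \emph{cutting at read $p$}.
\item For every integer $b\ge1$, $G$ is a sum of at most $M^{\ell/b}$
products with the same loads as $G$. Each is a concatenation of at most
$\max\{1,\lceil\ell/b\rceil\}$ products of length at most $b$, called
\emph{blocks}.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose read $p$ is the $e$-th read of the segment $(v,v',\sigma)$. Let $W$
be the set of nodes that make the $e$-th read of a variable of $V$ on some
path from $v$ to $v'$. By balance, a node of $W$ plays this role on every
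such path that contains it. So each path from $v$ to $v'$ contains exactly
one node of $W$, and as functions
\[
 (v,v',\sigma)=\sum_{w\in W}(v,w,\sigma)\cdot(w,v',\sigma).
\]
This proves the first part. For the second, cut at reads
$b+1,2b+1,\dots$. There are at most $\ell/b$ cuts.
\end{proof}

Let $I(K,m,\lambda)$ be the least integer $q\ge0$ such that every
$K$-product on at most $m$ variables is $(q,\lambda)$-fooled. This quantity
is nondecreasing in each argument. Since $\E f(\rho x)=f(0)$ for uniform
$x$,
\begin{equation}\label{eq:trivial}
 I(K,m,\lambda)\le m .
\end{equation}

\subsection{Trading One Read for Two Copies}\label{sec:copies}

We first record the expansion of Forbes and Kelley~\cite{FK18}. Let $X$ be
a linearly ordered set, let $t\ge1$ be an integer, and let $a_i$, $i\in X$,
be real numbers. Grouping the subsets of size at least $t$ by their $t$
smallest elements gives
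\begin{equation}\label{eq:fk}
 \prod_{i\in X}(1+a_i)=\sum_{\substack{S\subseteq X\\|S|<t}}a_S
 +\sum_{i\in X}\Biggl(\,\sum_{\substack{S\subseteq X,\ |S|=t\\ \max S=i}}
 a_S\Biggr)\prod_{\substack{i'\in X\\ i'>i}}(1+a_{i'}) .
\end{equation}
We will use it with $a_i=\rho x_iz_i$. Below, $\widetilde x$ denotes a
uniform element of $\bits^n$.

\begin{lemma}[Conditioning]\label{lem:condition}
Let $f:\bits^V\to\mathbb R$ be $(q,\lambda)$-fooled and let
$T\subseteq[n]\setminus V$. If $x\in\bits^n$ is $(q+|T|)$-wise independent,
then
\[
 \bigl|\E[x_Tf(\rho x)]-\E[\widetilde x_Tf(\rho\widetilde x)]\bigr|
 \le n^{-\lambda}.
\]
\end{lemma}

\begin{proof}
The coordinates of $x$ in $T$ are uniform. Conditioned on their values, the
coordinates in $V$ are $q$-wise independent. The first expectation is
therefore within $n^{-\lambda}$ of $\E[x_T]f(0)$, which equals the second.
\end{proof}

The next lemma bounds one remainder. It assumes nothing about $B$ beyond
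boundedness, which is why $B$ disappears from the induction.

\begin{lemma}[Two Copies]\label{lem:copies}
Let $L,R\subseteq[n]$ be disjoint, let $t\ge1$ be an integer, and let
$\mathcal S$ be a family of $t$-element subsets of $L$. Let
$A:\bits^L\times\bits^R\to[0,1]$ and $B:\bits^R\to[0,1]$. Define
\begin{equation}\label{eq:remainder}
 \Delta(x)=\E_{u}\ \E_{z\sim\rho x}
 \Bigl[\rho^t\sum_{S\in\mathcal S}x_Su_S\cdot A(u,z)B(z)\Bigr],
\end{equation}
where $u\in\bits^L$ is uniform and $z\in\bits^R$. Suppose that for all
$u,u'\in\bits^L$ the function
\[
 A_{u,u'}(z)=A(u,z)A(u',z)
\]
is $(q,4t)$-fooled. Then $\E\Delta(x)^2\le2n^{-2\delta t}$ for every
$(q+2t)$-wise independent $x$.
\end{lemma}

\begin{proof}
Put $\alpha_S(z)=\E_u[u_SA(u,z)]$ and
$\gamma(x,z)=\rho^t\sum_{S\in\mathcal S}x_S\alpha_S(z)$. Then
$\Delta(x)=\E_{z\sim\rho x}[\gamma(x,z)B(z)]$, so by Cauchy--Schwarz
\[
 \Delta(x)^2\le\Gamma(x):=\E_{z\sim\rho x}\gamma(x,z)^2 .
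\]
When $x=\widetilde x$, the vector $z$ is independent of the coordinates of
$\widetilde x$ in $L$. Orthogonality of characters and Parseval's identity
for $A(\cdot,z)$ give
\[
 \E\Gamma(\widetilde x)
 =\rho^{2t}\,\E_z\sum_{S\in\mathcal S}\alpha_S(z)^2\le\rho^{2t}.
\]
To compare $x$ with $\widetilde x$, expand the square using independent
uniform $u,u'\in\bits^L$:
\[
 \Gamma(x)=\rho^{2t}\sum_{S,S'\in\mathcal S}\ \E_{u,u'}
 \bigl[u_Su'_{S'}\cdot x_{S\triangle S'}\,A_{u,u'}(\rho x)\bigr].
\]
There are at most $n^{2t}$ pairs $(S,S')$. Each set $S\triangle S'$ has
size at most $2t$ and is disjoint from $R$. Lemma~\ref{lem:condition},
applied for each fixed $S,S',u,u'$, yields
\[
 \E\Gamma(x)\le\rho^{2t}+n^{2t}n^{-4t}\le2n^{-2\delta t}.\qedhere
\]
\end{proof}

\subsection{The Recursion for General $k$}\label{sec:recursion}

Put $\Lambda=16/\delta$. In the following lemma, $Y$ is the set of
exceptional variables. The induction is on the number of blocks that read
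each of the other variables.

\begin{lemma}[Block Elimination]\label{lem:eliminate}
Let $K,b\ge1$ and $j,m\ge0$ be integers, and let $\lambda\ge1$. Let
$G=g_1\cdots g_N$ be a $K$-product on a disjoint union $V=X\cup Y$, where
each block $g_a$ is a product. Suppose that $|Y|\le m$, that each block
reads at most $b$ distinct variables, and that each variable of $X$ is read
by at most $j$ blocks. Then $G$ is $(q,\lambda)$-fooled for
\[
 q=I\bigl(2^jK,\ m+jb,\ \Lambda^j\lambda\bigr)+(\Lambda^j-1)\lambda .
\]
\end{lemma}

\begin{proof}
Discard the variables of $X$ that no block reads. If $j=0$, what remains is
a $K$-product on $Y$, and the claim is the definition of $I$. Let $j\ge1$
and assume the lemma for $j-1$. Set
\[
 t=\Bigl\lceil\frac{\lambda+2}{\delta}\Bigr\rceil,\qquad
 q'=I\bigl(2^jK,\ m+jb,\ \Lambda^j\lambda\bigr)+(\Lambda^j-\Lambda)\lambda .
\]
We have $t\le4\lambda/\delta$. Hence $4t\le\Lambda\lambda$ and
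$q=q'+(\Lambda-1)\lambda\ge q'+2t$. Let $x$ be $q$-wise independent. We may
extend it to $\bits^n$ by independent uniform coordinates.

\medskip\noindent\emph{The expansion.}
Order $X$ by the index of the last block that reads each variable, breaking
ties arbitrarily. For $i\in X$, put $L_i=\{i'\in X:i'\le i\}$ and
$R_i=V\setminus L_i$. Write
\[
 G(\rho x)=\E_{z}\Bigl[G(z)\prod_{i\in V}(1+\rho x_iz_i)\Bigr],
\]
with $z$ uniform, and apply~\eqref{eq:fk} to the factors indexed by $X$.
This gives
\begin{equation}\label{eq:expand}
 G(\rho x)=\sum_{\substack{S\subseteq X\\|S|<t}}\rho^{|S|}x_S
 \E_{u}\bigl[u_S\,G_u(\rho x)\bigr]+\sum_{i\in X}\Delta_i(x).
\end{equation}
Here $u\in\bits^X$ is uniform and $G_u$ is the product on $Y$ obtained by
fixing $X$ to $u$. The term $\Delta_i$ has the form~\eqref{eq:remainder}
with $L=L_i$, $R=R_i$ and
$\mathcal S=\{S\subseteq L_i:|S|=t,\ i\in S\}$, and with $G$ in place of
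$AB$.

\medskip\noindent\emph{The low-degree part.}
Each $G_u$ is a $K$-product on at most $m$ variables, so it is
$(q',4t)$-fooled. The first sum in~\eqref{eq:expand} has at most $n^t$
terms, and its expectation at $\widetilde x$ is $G(0)$. By
Lemma~\ref{lem:condition}, its expectation at $x$ differs from $G(0)$ by at
most $n^tn^{-4t}\le n^{-\delta t}$.

\medskip\noindent\emph{The remainders.}
Fix $i\in X$ and let $g_a$ be the last block that reads $i$. By the choice
of the order, no later block reads a variable of $L_i$. So we may take
$A=g_1\cdots g_a$ and $B=g_{a+1}\cdots g_N$ in~\eqref{eq:remainder}. For
$u,u'\in\bits^{L_i}$ we have
\[
 A_{u,u'}=g'_1\cdots g'_a,\qquad g'_c(z)=g_c(u,z)\,g_c(u',z).
\]
This is a $2K$-product on $R_i$. The block $g'_c$ reads exactly those
variables of $R_i$ that $g_c$ reads, whatever $u$ and $u'$ are. In
particular, it reads at most $b$ distinct variables.

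Let $Y'$ consist of $Y$ and the variables of $R_i$ read by $g_a$, and put
$X'=R_i\setminus Y'$. Then $|Y'|\le m+b$. A variable of $X'$ follows $i$ in
the order and is not read by $g_a$, so the last block that reads it comes
after $g_a$. It is therefore read by at most $j-1$ of the blocks
$g'_1,\dots,g'_a$. Apply the induction hypothesis with $2K$, $m+b$ and
$\Lambda\lambda$ in place of $K$, $m$ and $\lambda$. It shows that
$A_{u,u'}$ is $(q',\Lambda\lambda)$-fooled, and hence $(q',4t)$-fooled.
Lemma~\ref{lem:copies} now gives $|\E\Delta_i(x)|\le\sqrt2\,n^{-\delta t}$.

Adding the errors, we obtain
\[
 |\E G(\rho x)-G(0)|\le(1+\sqrt2\,n)\,n^{-\delta t}
 \le n^{2-\delta t}\le n^{-\lambda}.\qedhere
\]
\end{proof}

Together with cutting, this trades the number of variables against the
load. Put $\mu=\log_nM\ge1$.

\begin{lemma}[One Level]\label{lem:level}
For every integer $K\ge1$ and all real $m,Q,\lambda\ge1$,
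\[
 I(K,m,\lambda)\le I\bigl(K2^K,\ m/Q,\ \lambda'\bigr)+\lambda',
 \qquad\text{where }\lambda'=\Lambda^K(\lambda+2K^2Q\mu).
\]
\end{lemma}

\begin{proof}
If $m<KQ$, then $m\le\lambda'$ and~\eqref{eq:trivial} suffices. Otherwise
put $b=\lfloor m/(KQ)\rfloor$, so that $m/(2KQ)\le b\le m/(KQ)$. A
$K$-product on at most $m$ variables has length at most $Km$. By
Lemma~\ref{lem:cut}, it is a sum of at most $M^{Km/b}\le n^{2K^2Q\mu}$
$K$-products with blocks of length at most $b$. In each of them, every
variable is read by at most $K$ blocks. Apply Lemma~\ref{lem:eliminate} to
each summand with $j=K$, no exceptional variables, and error exponent
$\lambda+2K^2Q\mu$. Since $Kb\le m/Q$, the independence it requires is at
most the stated bound. The errors add up to at most $n^{-\lambda}$.
\end{proof}

\begin{lemma}\label{lem:general}
Let $k,d\ge1$, let $K_d$ be as in Theorem~\ref{thm:main}, and let
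$\lambda\ge1$. Then
\[
 I(k,n,\lambda)\le3\,(48/\delta)^{2K_d}\bigl(\lambda+n^{1/(d+1)}\mu\bigr).
\]
\end{lemma}

\begin{proof}
Put $Q=n^{1/(d+1)}$, $\lambda_0=\lambda$ and
$\lambda_l=\Lambda^{K_l}(\lambda_{l-1}+2K_l^2Q\mu)$. Apply
Lemma~\ref{lem:level} $d$ times and then use~\eqref{eq:trivial}. Since
$\lambda_l\ge2\lambda_{l-1}$,
\[
 I(k,n,\lambda)\le I(K_{d+1},Q,\lambda_d)+\sum_{l=1}^d\lambda_l
 \le Q+2\lambda_d .
\]
The inequality $1+2K^2\le3^K$ holds for all integers $K\ge1$. By induction
it gives $\lambda_l\le(3\Lambda)^{K_1+\dots+K_l}(\lambda+Q\mu)$. Finally,
$K_1+\dots+K_d\le2K_d$ because $K_{l+1}\ge2K_l$.
\end{proof}

\subsection{The Recursion for Two Reads}\label{sec:twice}

In this subsection we take $\rho=1/2$ and $\delta=1/\log n$, so that
$n^{-\delta t}=2^{-t}$. Put
\[
 h=\bigl\lceil\sqrt{\log n\log\log n}\,\bigr\rceil,\qquad
 N=2^{h+2},\qquad Z=M^{N+3}.
\]
Write $f^{<t}$ and $f^{\ge t}$ for the parts of the multilinear polynomial
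$f$ of degree less than $t$ and at least $t$. We use a stronger induction
hypothesis than before. Let $J(m,t)$ be the least integer $q\ge0$ such that
\[
 \Bigl(\E\,G^{\ge t}(x/2)^2\Bigr)^{1/2}\le Z\,2^{-t}
\]
for every $2$-product $G$ on at most $m$ variables and every $q$-wise
independent $x$. Parseval's identity gives $J(m,t)\le m$.

\begin{lemma}\label{lem:twice-step}
Let $m\le n$ and $t\ge\log(NZ)$ be positive integers. Put
$b=\lceil2m/N\rceil$ and $t'=\lceil5t\log n\rceil$. Then
\[
 J(m,t)\le2t+\max\{J(b,t'),\ 2Nt'\}.
\]
\end{lemma}

\begin{proof}
Let $q=\max\{J(b,t'),2Nt'\}$. The proof has three steps.

\medskip\noindent\emph{Products on disjoint sets.}
Suppose $f=\prod_cf_c$ has at most $N$ factors, which are $2$-products on
pairwise disjoint sets of at most $b$ variables. We claim that $f$ is
$(q,4t)$-fooled. Let $x$ be $q$-wise independent and put
$\phi_c=f_c^{<t'}(x/2)$. Because the sets are disjoint,
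$f(x/2)=\prod_cf_c(x/2)$, and so
\[
 f(x/2)-\prod_c\phi_c=\sum_c\Bigl(\prod_{c'<c}\phi_{c'}\Bigr)\cdot
 f_c^{\ge t'}(x/2)\cdot\prod_{c'>c}f_{c'}(x/2).
\]
In each summand the last factor lies in $[0,1]$. The first factor has
degree less than $Nt'$. Its second moment is thus the same as for uniform
$x$, where it is at most $1$ by independence and Parseval's identity. By
Cauchy--Schwarz, the right side has expected absolute value at most
\[
 NZ\,2^{-t'}\le2^tn^{-5t}\le n^{-4t}.
\]
Also $\E\prod_c\phi_c=\prod_cf_c(0)=f(0)$, again by the degree bound. This
proves the claim.

\medskip\noindent\emph{An expansion that follows the computation.}
Let $G$ be a $2$-product on $V$, with $|V|\le m$ and length $\ell\le2m$. We
may assume that every variable of $V$ is read. For each $1\le p\le\ell$,
cut $G$ at read $p$ and, if $p<\ell$, also at read $p+1$. This gives
\[
 G=\sum_{\omega\in\Omega_p}A_\omega B_\omega,\qquad|\Omega_p|\le M^2,
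\]
where $A_\omega$ makes the first $p$ reads and $B_\omega$ makes the rest.
The index $\omega$ determines the variable $i_\omega$ of read $p$. Let
$R_\omega$ be the set of variables read by $B_\omega$, and let
$L_\omega=V\setminus R_\omega$.

Fix $z$ with $G(z)=1$. The computations of the segments on $z$ form a
sequence of $\ell$ reads. Order $V$ by the position of the last read in
this sequence. For each $p$, exactly one $\omega\in\Omega_p$ has
$A_\omega(z)B_\omega(z)=1$. For this $\omega$, read $p$ is the last read of
its variable if and only if $i_\omega\in L_\omega$. In that case $L_\omega$
consists of $i_\omega$ and the variables that precede it in the order.
Apply~\eqref{eq:fk} with this order and $a_i=x_iz_i/2$, multiply by $G(z)$,
and average over uniform $z$. The sets of size less than $t$ contribute
$G^{<t}(x/2)$, which does not depend on the orders used. Therefore
\[
 G^{\ge t}(x/2)=\sum_{p=1}^{\ell}\
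 \sum_{\omega\in\Omega_p:\ i_\omega\in L_\omega}\Delta_\omega(x),
\]
where $\Delta_\omega$ is given by~\eqref{eq:remainder} with
$L_\omega,R_\omega,A_\omega,B_\omega$ and
$\mathcal S=\{S\subseteq L_\omega:|S|=t,\ i_\omega\in S\}$.

\medskip\noindent\emph{Bounding the remainders.}
By Lemma~\ref{lem:cut}, $A_\omega$ is a sum of at most $M^N$ products
$A=\prod_cg_c$, each with at most $N$ blocks of length at most $b$. Split
$\Delta_\omega$ into the corresponding terms. Every variable of $R_\omega$
is read by $B_\omega$, so $A$ reads it at most once. Hence, for all
$u,u'\in\bits^{L_\omega}$, the functions $g_c(u,\cdot)g_c(u',\cdot)$ are
$2$-products on pairwise disjoint sets of at most $b$ variables. By the
first step, $A_{u,u'}$ is $(q,4t)$-fooled.

Now let $x$ be $(q+2t)$-wise independent. By Lemma~\ref{lem:copies}, each
term has $L_2$ norm at most $\sqrt2\cdot2^{-t}$. There are at most
$2nM^{N+2}$ terms in total, and $2\sqrt2\,n\le M$. The triangle inequality
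bounds the $L_2$ norm of $G^{\ge t}(x/2)$ by $Z2^{-t}$.
\end{proof}

\begin{lemma}\label{lem:twice}
For $\rho=1/2$ and $\lambda\ge1$, we have
$I(2,n,\lambda)\le2^{O(h)}(\lambda+\log M)$.
\end{lemma}

\begin{proof}
Let $t=\lceil\log(NZ)+\lambda\log n\rceil$, and let $x$ be
$\max\{t,J(n,t)\}$-wise independent. For a $2$-product $G$ we have
$\E G^{<t}(x/2)=G(0)$, so
\[
 |\E G(x/2)-G(0)|\le Z2^{-t}\le n^{-\lambda}.
\]
It remains to bound $J(n,t)$. While $m>N$, an application of
Lemma~\ref{lem:twice-step} divides $m$ by at least $N/4=2^h$ and multiplies
$t$ by at most $6\log n$. After at most $D=\lceil(\log n)/h\rceil$
applications we have $m\le N$, and we use $J(m,\cdot)\le N$. Thus
$J(n,t)=O\bigl(Nt\,(6\log n)^D\bigr)$. By the choice of $h$, both $N$ and
$(6\log n)^D$ are $2^{O(h)}$, and $t\le2^{O(h)}(\lambda+\log M)$.
\end{proof}

\subsection{Seed Length, Space and Derandomization}\label{sec:generator}

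The generator is the polarizing random walk of~\cite{CHHL19}. Let
$\rho\le1/2$ be a power of two and let $q\ge1$ be an integer. Put
$r=\lceil8\rho^{-2}\ln(2n/\varepsilon)\rceil$. Draw independent vectors
$x^1,\dots,x^r\in\bits^n$, each $q$-wise independent. Set $y^0=0$ and
\[
 y^j_i=y^{j-1}_i+\bigl(1-|y^{j-1}_i|\bigr)\rho x^j_i ,
\]
and output $\sign(y^r)$, with $\sign(0)=1$.

Each $x^j$ is obtained by evaluating a random polynomial of degree less
than $q$ at $n$ points of the field of size $2^{\lceil\log n\rceil}$ and
keeping one bit of each value. The seed length is $rq\lceil\log n\rceil$.
Each $y^j_i$ is a dyadic rational with $O(r\log(1/\rho))$ bits, so the
generator is explicit when $\rho\ge1/n$. The following lemma is
from~\cite{CHHL19}; we include the short proof.

\begin{lemma}\label{lem:walk}
Let $f:\bits^n\to[0,1]$. Suppose that every restriction $g$ of $f$
satisfies $|\E g(\rho x)-g(0)|\le\varepsilon/(2r)$ for all $q$-wise
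independent $x$. Then $|\E f(\sign(y^r))-f(0)|\le\varepsilon$.
\end{lemma}

\begin{proof}
Given $y\in[-1,1]^n$, fix each coordinate $i$ to $\sign(y_i)$ independently
with probability $|y_i|$, and let $g$ be the resulting restriction. By
multilinearity, for every $\xi\in[-1,1]^n$, $\E_g g(\xi)$ is the value of
$f$ at the point with coordinates $y_i+(1-|y_i|)\xi_i$. Taking $y=y^{j-1}$
and comparing $\xi=\rho x^j$ with $\xi=0$ shows that each step changes
$\E f(y^j)$ by at most $\varepsilon/(2r)$.

Next, $1-|y^j_i|\le(1-|y^{j-1}_i|)\bigl(1-\sign(y^{j-1}_i)\rho x^j_i\bigr)$,
and $x^j_i$ is a uniform sign independent of $y^{j-1}$. Since
$(\sqrt{1+\rho}+\sqrt{1-\rho})/2\le1-\rho^2/8$,
\[
 \E\bigl(1-|y^r_i|\bigr)\le\E\sqrt{1-|y^r_i|}\le(1-\rho^2/8)^r
 \le\frac{\varepsilon}{2n}.
\]
Finally, $|f(y)-f(\sign(y))|\le\sum_i(1-|y_i|)$. So taking signs adds at
most $\varepsilon/2$ to the error.
\end{proof}

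\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:two}]
We may assume $k\le s$. By Lemma~\ref{lem:balanced}, we may replace the
given program by a balanced program $P$ with at most $M=3kns$ nodes. If $P$
has no accepting sink, there is nothing to prove. Otherwise, every
restriction of its function is a single segment from the start node to the
accepting sink, and hence a $k$-product. By Lemma~\ref{lem:walk}, it
suffices to take
\[
 q\ge I(k,n,\lambda),\qquad\lambda=1+\log_n(2r/\varepsilon).
\]
Our upper bounds on $I$ depend on $P$ only through $M$, so one generator
works for all the programs. For the choices of $\rho$ below,
$\lambda\log n=O(\log(n/\varepsilon))$. Also $\mu\log n=\log M=O(\log(ns))$.

For Theorem~\ref{thm:main}, take $\rho=2^{-\lceil(\delta/2)\log n\rceil}$.
Then $1/n\le\rho\le n^{-\delta/2}$ and
$r=O(n^\delta\log(n/\varepsilon))$. Lemma~\ref{lem:general}, with
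$\delta/2$ in place of $\delta$, lets us choose $q$ with
\[
 q\log n=O\bigl((96/\delta)^{2K_d}\,n^{1/(d+1)}\log(ns/\varepsilon)\bigr).
\]
Multiplying by $r$ gives the stated seed length.

Now let $k$ be constant and $n$ large, and take
$d=\lfloor(\log^*n)/2\rfloor$ and $\delta=1/d$. Since
$4K_{l+1}\le2^{4K_l}$, the number $4K_d$ is at most a tower of $d-1$ twos
topped by $4k$. This is at most $\log\log n$ for large $n$. Hence
$(96/\delta)^{2K_d}\le(96\log^*n)^{\log\log n}=n^{o(1/\log^*n)}$, while
$n^{1/(d+1)+\delta}=n^{O(1/\log^*n)}$.

For Theorem~\ref{thm:two}, take $\rho=1/2$, so that
$r=O(\log(n/\varepsilon))$. Lemma~\ref{lem:twice} lets us choose $q$ with
$q\log n=2^{O(h)}\log(ns/\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:machines}]
Fix a machine and an input of length $n$. Addresses have $O(\log n)$ bits,
so there are $\mathrm{poly}(n)$ of them. Consider the configurations,
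stamped with the time, that are reachable under some sequence of answers
and in which the machine either makes a query or has halted. Join each
querying configuration to the next such configuration under each of the two
answers. This is a branching program of size $\mathrm{poly}(n)$ with the
same acceptance probability as the machine. Every directed path in it is
part of a run under some sequence of answers, so the program is read-$k$.

Take the generator of Theorem~\ref{thm:main}, or of Theorem~\ref{thm:two}
if $k=2$, with $\varepsilon=1/10$. Run the machine once for each seed,
recomputing an output bit of the generator whenever it is queried, and
accept if most runs accept. The answer is correct because
$1/3+1/10<1/2$. The space used is linear in the seed length.
\end{proof}

\section*{Statement of AI use}

This paper, including its proofs, was produced by an AI system (Claude). It
has not been checked by a human referee or by a proof assistant.

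\begin{thebibliography}{CHHL19}

\bibitem[Ajt05]{Ajt05}
M.~Ajtai. A non-linear time lower bound for Boolean branching programs.
\emph{Theory of Computing}, 1:149--176, 2005.

\bibitem[BJS01]{BJS01}
P.~Beame, T.~S. Jayram, and M.~Saks. Time-space tradeoffs for branching
programs. \emph{J. Comput. Syst. Sci.}, 63(4):542--572, 2001.

\bibitem[BNS92]{BNS92}
L.~Babai, N.~Nisan, and M.~Szegedy. Multiparty protocols, pseudorandom
generators for logspace, and time-space trade-offs.
\emph{J. Comput. Syst. Sci.}, 45(2):204--232, 1992.

\bibitem[BPW12]{BPW12}
A.~Bogdanov, P.~Papakonstantinou, and A.~Wan. Pseudorandomness for linear
length branching programs and stack machines. In \emph{RANDOM}, 2012.

\bibitem[BRS93]{BRS93}
A.~Borodin, A.~Razborov, and R.~Smolensky. On lower bounds for
read-$k$-times branching programs. \emph{Computational Complexity},
3:1--18, 1993.

\bibitem[CHHL19]{CHHL19}
E.~Chattopadhyay, P.~Hatami, K.~Hosseini, and S.~Lovett. Pseudorandom
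generators from polarizing random walks. \emph{Theory of Computing},
15(10):1--26, 2019.

\bibitem[CHW26]{CHW26}
K.~Cheng, S.~Huang, and R.~Wu. Simulating space bounded read-$k$ PTMs with
space bounded read-once PTMs. arXiv:2611.17690, 2026.

\bibitem[CLTW23]{CLTW23}
L.~Chen, X.~Lyu, A.~Tal, and H.~Wu. New PRGs for
unbounded-width/adaptive-order read-once branching programs. In
\emph{ICALP}, pages 39:1--39:20, 2023.

\bibitem[CW26]{CW26}
K.~Cheng and R.~Wu. SC derandomization for regular ROBPs and models beyond
BPL. arXiv:2609.23603, 2026.

\bibitem[DL26]{DL26}
Doron and Lang. Improved pseudorandom generators for read-$k$ branching
programs. 2026. Cited as described in~\cite{CHW26}.

\bibitem[FK18]{FK18}
M.~A. Forbes and Z.~Kelley. Pseudorandom generators for read-once branching
programs, in any order. In \emph{FOCS}, 2018. arXiv:1808.06265.

\bibitem[GV20]{GV20}
R.~Gurjar and B.~L. Volk. Pseudorandom bits for oblivious branching
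programs. \emph{ACM Trans. Comput. Theory}, 12(2), 2020. arXiv:1708.02054.

\bibitem[HLV18]{HLV18}
E.~Haramaty, C.~H. Lee, and E.~Viola. Bounded independence plus noise fools
products. \emph{SIAM J. Comput.}, 47(2):493--523, 2018.

\bibitem[IMZ19]{IMZ19}
R.~Impagliazzo, R.~Meka, and D.~Zuckerman. Pseudorandomness from shrinkage.
\emph{J. ACM}, 66(2), 2019.

\bibitem[INW94]{INW94}
R.~Impagliazzo, N.~Nisan, and A.~Wigderson. Pseudorandomness for network
algorithms. In \emph{STOC}, pages 356--364, 1994.

\bibitem[KvM02]{KvM02}
A.~Klivans and D.~van Melkebeek. Graph nonisomorphism has subexponential
size proofs unless the polynomial-time hierarchy collapses.
\emph{SIAM J. Comput.}, 31(5):1501--1526, 2002.

\bibitem[Nis92]{Nis92}
N.~Nisan. Pseudorandom generators for space-bounded computation.
\emph{Combinatorica}, 12(4):449--461, 1992.

\bibitem[Nis93]{Nis93}
N.~Nisan. On read-once vs.\ multiple access to randomness in logspace.
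\emph{Theoret. Comput. Sci.}, 107(1):135--144, 1993.

\bibitem[Oko93]{Oko93}
E.~A. Okol'nishnikova. On lower bounds for branching programs.
\emph{Siberian Adv. Math.}, 3(1):152--166, 1993.

\bibitem[Ope26]{Ope26}
OpenAI. Exact derandomization of logarithmic space:
$\mathsf L=\mathsf{RL}=\mathsf{BPL}$. Preprint, September 2026.

\bibitem[SZ99]{SZ99}
M.~Saks and S.~Zhou.
$\mathrm{BP_HSPACE}(S)\subseteq\mathrm{DSPACE}(S^{3/2})$.
\emph{J. Comput. Syst. Sci.}, 58(2):376--403, 1999.

\end{thebibliography}

\end{document}
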